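\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[The negative $\sigma_k$-Yamabe equation]{Singular solutions and partial regularity for the $\sigma_k$-Yamabe equation in the negative cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq3$ and $2\leq k\leq n$, we show that on every closed $n$-manifold where the negative $\sigma_k$-Yamabe problem can be posed, there is a nonempty open set of admissible conformal classes with no classical solution. We also prove that viscosity solutions are smooth outside a closed set of measure zero.
\end{abstract}
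\maketitle

\section{Introduction}

In this paper we answer, in the negative, the question of classical solvability on closed manifolds $(M^n,g)$ of the equation
\begin{equation}\label{E}
\sigma_k\left(g^{-1}W_g[u]\right)=e^{2ku},\qquad g^{-1}W_g[u]\in\Gamma_k,
\end{equation}
where $n\geq3$, $2\leq k\leq n$, and
\[
W_g[u]=\nabla^2u-du\otimes du+\tfrac12|\nabla u|^2g-A_g .
\]
Here $A_g=\frac1{n-2}\big(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}g\big)$ is the Schouten tensor, $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues, and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.

Equation (\ref{E}) comes from conformal geometry. Put $Q(g)=\sigma_k(-g^{-1}A_g)$, and call $g$ \emph{admissible} if $-g^{-1}A_g\in\Gamma_k$ everywhere. Since $W_g[u]=-A_{e^{2u}g}$, the equation says that $e^{2u}g$ is admissible and $Q(e^{2u}g)=1$. The $\sigma_k$-Yamabe problem in the negative cone asks whether every admissible metric on a closed manifold is conformal to a smooth one with $Q=1$. For $k=1$ this is the easy case of the Yamabe problem. For $k\geq2$ it has been open since the work of Viaclovsky [V] and Gursky--Viaclovsky [GV]. When $n=3$ and $k=2$, (\ref{E}) is the special Lagrangian equation of critical phase, $\sum\arctan\lambda_i=\pi/2$, for the eigenvalues of minus the Schouten tensor.

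Our main result is the following.

\begin{theorem}\label{T1}
Let $n\geq3$ and $2\leq k\leq n$. Let $g$ be a smooth admissible metric on a closed connected manifold $M^n$. Then there are smooth admissible metrics $g'$, arbitrarily close to $g$ in $C^1$, for which no viscosity solution of (\ref{E}) is $C^1$. The same holds for all smooth metrics in a $C^2$ neighborhood of $g'$.
\end{theorem}

The proof uses a gradient estimate which is linear in the oscillation and survives the subtraction of affine functions.

\begin{theorem}\label{T2}
Let $g$ be a smooth metric on $B_r\subset\mathbb R^n$ with $|g^{-1}|+\|g\|_{C^2}\leq\Lambda$. Let $u\leq\Lambda$ be a viscosity solution of (\ref{E}) in $B_r$, and let $\ell$ be affine with $|D\ell|\leq\Lambda$. There are $c,C>0$, depending only on $n$ and $\Lambda$, such that if $r\leq c$ and $\osc_{B_r}(u-\ell)\leq c$, then
\[
\Lip\left(u-\ell;B_{r/2}\right)\leq C\Big[\frac1r\osc_{B_r}(u-\ell)+r\Big].
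\]
\end{theorem}

This estimate also limits the size of the singular set.

\begin{theorem}\label{T3}
Let $n\geq3$ and $2\leq k\leq n$. Every viscosity solution of (\ref{E}) on a smooth Riemannian manifold is smooth outside a closed set of measure zero.
\end{theorem}

The conformal classes in Theorem \ref{T1} contain no $C^2$ metric of constant $\sigma_k$ curvature at all. Indeed, such a metric $e^{2u}g'$ would be admissible at a minimum point of $u$, hence everywhere by continuity, and a constant multiple of it would solve (\ref{E}). Theorem \ref{T3} applies in particular to the $\sigma_k$-Loewner--Nirenberg problem on Euclidean domains, and confirms the conjecture of Li and Nguyen [LN] that its solutions are smooth away from a null set.

For the equation in the positive cone, interior Hessian estimates were proved by Guan and Wang [GW]. In the negative cone, Viaclovsky [V] obtained $C^0$ and $C^1$ bounds. Gursky and Viaclovsky [GV] found smooth solutions when $W$ is replaced by $W+\delta(\tr_gW)g$ with $\delta>0$, and Li and Nguyen [LN] obtained Lipschitz viscosity solutions of (\ref{E}) on closed admissible manifolds. By Theorem \ref{T1}, Lipschitz cannot be improved to $C^1$.

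Singularities were known in other settings. Sheng, Trudinger and Wang [STW] showed that the purely local Hessian estimate fails. The solution of the $\sigma_k$-Loewner--Nirenberg problem is not differentiable on an annulus [LN], or more generally when the boundary is disconnected, as Li, Nguyen and Xiong [LNX] proved with minimal hypersurfaces. Duncan and Nguyen [DN] study the structure of such hypersurface singularities. These examples do not decide the closed case, where a smooth admissible metric is given and supplies both a smooth subsolution and a smooth supersolution. As for Theorem \ref{T3}, Wu [W] proved partial regularity results for $k>n/2$.

Our argument has parallels in the work of Warren and Yuan [WY] on special Lagrangian equations with large phase. They treat the gradient graph as the basic object, and represent it anew by a Lewy rotation. They also prove a gradient estimate that is linear in the oscillation. Both ideas have analogues for (\ref{E}). Their Jacobi inequality does not, because the term $\frac12|\nabla u|^2g$ enters with the wrong sign, and so the gradient graph is free to turn vertical.

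The heuristic argument for Theorem \ref{T1} runs as follows. After a rotation by $\pi/2$ in one coordinate plane, (\ref{E}) becomes an analytic equation whose solutions can pass through the vertical position. We take a solution that does so on a small patch. Three perturbations of it, rotated back, give a subsolution, a supersolution and a smooth admissible function. We implant the last one in $M$. Outside the implant, we corrugate the metric until $Q$ is almost $1$. The barriers then become global, and they force the solution to have an interior maximum along a nearly minimal hypersurface. A $C^1$ solution would be almost subharmonic there, which is a contradiction.

Several ideas are borrowed. Cauchy--Kovalevskaya solutions were rotated into singular special Lagrangian graphs by Nadirashvili--Vl\u{a}du\c{t} [NV] and Wang--Yuan [WdY]. The corrugation is a step of convex integration [G]. Proposition \ref{Pmax} is a local, quantitative form of the obstruction in [LNX]. Theorem \ref{T2} combines the argument of Trudinger [T] and Chou--Wang [CW] with the method of Ishii--Lions [IL]. The passage from there to partial regularity follows Shankar--Yuan [SY].

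We do not know whether the singular set always has dimension at most $n-1$. Our corrugation does not preserve conformal flatness, so we also leave open the case of closed conformally flat manifolds.

\textbf{Notation.} We write $x=(y,t)\in\mathbb R^{n-1}\times\mathbb R$, $g_0$ for the Euclidean metric, and $W=W_{g_0}$. The restriction of a quadratic form $X$ to the hyperplane $e^\perp$ is $X|e^\perp$. A continuous function $u$ is a \emph{viscosity solution} if, at the point of contact,
\begin{itemize}
\item every $C^2$ function $\varphi$ touching $u$ from above has $g^{-1}W_g[\varphi]\in\Gamma_k$ and $Q(e^{2\varphi}g)\geq1$;
\item no $C^2$ function $\varphi$ touching $u$ from below has $g^{-1}W_g[\varphi]\in\Gamma_k$ and $Q(e^{2\varphi}g)>1$.
\end{itemize}
This notion is conformally invariant. The letters $c,C$ denote positive constants, and $f_1\approx f_2$ means $cf_2\leq f_1\leq Cf_2$.

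\section{Preliminaries}

\subsection{The cone}

We recall standard facts from [CNS]. The set $\Gamma_k$ of symmetric matrices is an open convex cone and a component of $\{\sigma_k>0\}$. It is preserved by adding nonnegative matrices. The function $\sigma_k^{1/k}$ is increasing and concave on it, hence superadditive. On $\Gamma_k\subset\Gamma_2$ we have $|X|\leq\tr X$. For every symmetric $X$ and $e\neq0$,
\begin{equation}\label{rank1}
\sigma_k(X+s\,e\otimes e)=\sigma_k(X)+s|e|^2\sigma_{k-1}(X|e^\perp).
\end{equation}
Moreover,
\begin{equation}\label{crit}
X\in\Gamma_k\quad\Longleftrightarrow\quad X|e^\perp\in\Gamma_{k-1}\ \text{ and }\ \sigma_k(X)>0 .
\end{equation}
The forward implication is the ellipticity of $\sigma_2,\dots,\sigma_k$. For the converse, (\ref{rank1}) shows that $X+s\,e\otimes e$ has $\sigma_k>0$ for all $s\geq0$, and lies in $\Gamma_k$ for large $s$. In particular, a matrix in $\Gamma_k$ has positive trace on every hyperplane.

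\begin{lemma}\label{Lcone}
If $X\in\Gamma_k$, $|e|=1$ and $X(e,e)\leq-a<0$, then $X+a(e\otimes e-I/n)\in\Gamma_k$.
\end{lemma}

\begin{proof}
Let $Y\in\Gamma_k$ with $Y(e,e)\leq0$. Averaging $Y$ with its reflection across $e^\perp$ and using concavity, we get
\[
\sigma_{k-1}(Y)\leq\sigma_{k-1}(Y|e^\perp)+Y(e,e)\sigma_{k-2}(Y|e^\perp)\leq\sigma_{k-1}(Y|e^\perp).
\]
Let $X_s=X+s(e\otimes e-I/n)$ for $0\leq s\leq a$. As long as $X_s\in\Gamma_k$,
\[
\frac d{ds}\sigma_k(X_s)=\sigma_{k-1}(X_s|e^\perp)-\frac{n-k+1}n\sigma_{k-1}(X_s)\geq0 .
\]
So $X_s$ never reaches $\partial\Gamma_k$.
\end{proof}

\subsection{Lewy rotation}

We rotate the gradient graph of $u$ by $\pi/2$ in the $(t,u_t)$ plane. The new independent variables are $y$ and $p=u_t$. Up to sign, the new potential is the partial Legendre transform of $u$.

For any smooth function $w(y,p)$, set
\begin{gather*}
\xi=(-D_yw,\,p),\qquad e=(-D_yw_p,\,1),\\
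B[w]=\diag(-D_y^2w,0)-\xi\otimes\xi+\tfrac12|\xi|^2I,\qquad T[w]=B[w]\,|\,e^\perp,\\
N[w]=|e|^2\sigma_{k-1}(T[w]),\qquad E[w]=\exp\big(2k(pw_p-w)\big)-\sigma_k(B[w]),\\
\mathcal L[w]=w_{pp}E[w]-N[w].
\end{gather*}
Only $\mathcal L$ involves $w_{pp}$. By (\ref{rank1}), $N$ is a polynomial in $B$ and $e$.

\begin{proposition}\label{Prot}
Near a point where $w_{pp}>0$, define $u(y,t)$ by $t=w_p$ and $u=tp-w$. Then $W[u]\,|\,e^\perp=T[w]$ and
\[
\sigma_k(W[u])=\sigma_k(B[w])+\frac{N[w]}{w_{pp}}=\exp(2ku)-\frac{\mathcal L[w]}{w_{pp}} .
\]
If this quantity is positive and $T[w]>0$, then $W[u]\in\Gamma_k$.
\end{proposition}

\begin{proof}
We have $Du=\xi$ and $dp=e\cdot dx/w_{pp}$. Hence $D^2u=\diag(-D_y^2w,0)+e\otimes e/w_{pp}$, that is, $W[u]=B[w]+e\otimes e/w_{pp}$. Now apply (\ref{rank1}) and (\ref{crit}).
\end{proof}

\subsection{Subharmonicity along a hypersurface}

The next result is the obstruction to $C^1$ regularity.

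\begin{proposition}\label{Pmax}
There is $c_0=c_0(n)>0$ with the following property. Let $0<t_1<r\leq1$ and $0<a\leq c_0$. Let $g$ be a smooth metric on $\{|y|\leq r,\ |t|\leq r\}$ with $\|g-g_0\|_{C^2}\leq c_0a$. Suppose that $u$ is a $C^1$ viscosity solution of (\ref{E}) near $\Omega=\{|y|\leq r,\ |t|\leq t_1\}$, and
\[
|Du|\leq c_0\ \text{ in }\Omega,\qquad u_t(y,-t_1)<0<u_t(y,t_1)\ \text{ for }|y|\leq r .
\]
Then
\begin{equation}\label{max}
\min_{|t|\leq t_1}u(0,t)\leq\max_{|y|=r,\ |t|\leq t_1}u+ar^2 .
\end{equation}
\end{proposition}

\begin{proof}
Step 1. We construct the hypersurface. Choose a smooth function $f(y,t)$ with $|f|\leq2c_0$, with $|f-u_t|\leq a$ on $\Omega$, and with $\pm f>0$ for $\pm t\geq t_1$. For a covector $\nu$, let
\[
P^{ij}(x,\nu)=g^{ij}-\nu^i\nu^j/|\nu|_g^2 .
\]
Then $P^{ij}X_{ij}$ is the $g$-trace of $X$ on $\ker\nu$. With $\nu=(-Db,1)$, we solve
\begin{equation}\label{graph}
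\sum_{i,j<n}P^{ij}\big((y,b),\nu\big)b_{ij}=nf(y,b)\ \text{ in }\{|y|<r\},\qquad b=0\ \text{ on }\{|y|=r\}.
\end{equation}

To do so, consider the functions $b\in C^{1,1/2}$ with zero boundary values and $|Db|\leq\theta$, where $\theta=\theta(n)$ is small. Insert such a $b$ in the coefficients and the right side, and let $\tilde b\in C^{2,1/2}$ solve the resulting linear problem. The coefficients are uniformly close to $\delta_{ij}$. The $W^{2,4n}$ estimate for the Laplacian therefore gives a uniform $C^{1,3/4}$ bound for $\tilde b$, and $|D\tilde b|\leq C(n)c_0r\leq\theta$. Schauder's fixed point theorem yields a $C^2$ solution of (\ref{graph}). The sign of $f$ and the maximum principle give $|b|<t_1$.

Step 2. Suppose that (\ref{max}) fails. For large $\lambda$, the function
\[
u+a|y|^2-\tfrac\lambda2\big(t-b(y)\big)^2
\]
attains its maximum over $\Omega$ at an interior point $(y,t)$, and $t-b(y)\to0$ as $\lambda\to\infty$. Put $q=\lambda(t-b(y))$. At this point $u$ is touched from above by a function $\varphi$ with
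\[
D\varphi=q\nu-2a(y,0),\qquad D^2\varphi=\lambda\,\nu\otimes\nu-\diag(2aI+qD^2b,\,0).
\]
In particular $q=u_t(y,t)$. Thus $|q|\leq c_0$ and $|f(y,b)-q|\leq a+o(1)$. Also $|D\varphi|_g^2\leq2q^2+C(n)a^2$.

The trace of $W_g[\varphi]$ on $\ker\nu$ is positive, and $\nu\otimes\nu$ does not contribute to it. Using (\ref{graph}), we obtain
\begin{align*}
0&<-2a-nq\,f(y,b)+\tfrac{n-1}2|D\varphi|_g^2+C(n)c_0a+o(1)\\
&\leq-2a-q^2+C(n)c_0a+o(1).
\end{align*}
This is impossible when $c_0$ is small and $\lambda$ is large.
\end{proof}

\subsection{Corrugation}

We finish the preliminaries by showing that $Q$ can be lowered at will by $C^1$ small changes of the metric.

\begin{proposition}\label{Pcor}
Let $g$ be a smooth admissible metric on a closed manifold $M$. Let $\tau:M\to(0,1]$ be continuous, and let $\delta>0$. Then there is a smooth admissible metric $g'$ such that $g'=g$ on $\{\tau=1\}$ and
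\[
\|g'-g\|_{C^1}<\delta,\qquad\big|\ln Q(g')-\ln\big(\tau Q(g)\big)\big|<\delta .
\]
\end{proposition}

\begin{proof}
Approximate $\ln\tau$ uniformly by a finite sum of nonpositive continuous functions, each compactly supported in a coordinate ball contained in $\{\tau<1\}$. We treat the summands one after another. It is thus enough to consider $\ln\tau$ compactly supported in a coordinate ball $O$, and to change the metric only in $O$.

Take an orthonormal coframe on $O$ with $\omega^n=dx^n/|dx^n|_g$, and identify tensors with matrices. Put
\[
X=-A_g,\qquad H=\omega^1\otimes\omega^1-\omega^2\otimes\omega^2,\qquad H'=\omega^n\otimes\omega^n .
\]
Since $n\geq3$, the traceless tensor $H$ annihilates $\nabla x^n$.

Step 1. We find a loop with mean $X$ in the level set $\{\sigma_k=\tau Q(g)\}\cap\Gamma_k$. Fix $x\in O$. Let $J\ni0$ be the open interval of all $z$ for which $(X+zH)|\ker\omega^n\in\Gamma_{k-1}$. On $J$ define
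\[
\beta(z)=\frac{\tau Q(g)-\sigma_k(X+zH)}{\sigma_{k-1}\big((X+zH)|\ker\omega^n\big)} .
\]
By (\ref{rank1}) and (\ref{crit}), the epigraph of $\beta$ is the set of $(z,b)$ for which $X+zH+bH'$ lies in $\Gamma_k$ and has $\sigma_k\geq\tau Q(g)$. This set is closed and convex. Since the norm is at most the trace on $\Gamma_k$, the function $\beta$ is bounded below and tends to $+\infty$ at both ends of $J$. Being rational, it is strictly convex and has a pole at each finite end.

It follows that the mean of $\beta(a\cos\theta)$ over $\theta\in\mathbb R/2\pi\mathbb Z$ increases strictly from $\beta(0)\leq0$ to $+\infty$, as $a$ runs through $[0,\operatorname{dist}(0,\partial J))$. Let $a(x)$ be its unique zero, and put $b(x,\theta)=\beta(a(x)\cos\theta)$. Strict monotonicity shows that $a$ and $b$ are continuous. Both vanish where $\tau=1$. The desired loop is
\begin{equation}\label{loop}
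\theta\longmapsto X+a(x)\cos\theta\,H+b(x,\theta)H' .
\end{equation}
We now mollify $a$ and $b$ in $x$. They remain compactly supported in $O$, $b$ still has mean zero, and the loop moves arbitrarily little.

Step 2. Let $b_2(x,\theta)$ be periodic with mean zero and $\partial_\theta^2b_2=b$. Set
\[
g'=g+\frac{2}{\lambda^2|dx^n|_g^2}\Big[-(n-2)a(x)\cos(\lambda x^n)H+b_2(x,\lambda x^n)\,g\Big].
\]
Then $g'-g=O(1/\lambda)$ in $C^1$, and $g'$ is bounded in $C^2$. Up to $O(1/\lambda)$, the curvature changes only through the terms in which two derivatives fall on $\lambda x^n$. A traceless perturbation annihilating $\nabla x^n$ changes $\mathrm{Ric}$ by $-\frac12$ times its Laplacian, and leaves the scalar curvature unchanged. A perturbation $2\phi g$ changes $-A$ by $\nabla^2\phi$. Hence $-A_{g'}$ equals (\ref{loop}) at $\theta=\lambda x^n$, up to $O(1/\lambda)$. The conclusion follows for large $\lambda$.
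\end{proof}

\section{Proof of Theorem 1.2}

Constants in this section depend on $n$ and $\Lambda$. Put $v=u-\ell$, $m=\osc_{B_r}v+r^2$ and $L=C_0m/r$, with $C_0\geq6$ to be chosen. Let $\omega(d)=d-d^2/r$. Fix $x_1\in B_{r/2}$, and consider
\[
\Phi(x,z)=v(x)-v(z)-L\omega(|x-z|)-\frac{16m}{r^2}|z-x_1|^2
\]
for $|x-z|\leq r/4$ and $|z-x_1|\leq r/4$. It suffices to prove $\Phi\leq0$, since the choice $z=x_1$ then gives the Lipschitz bound $L$.

Step 1. Suppose that $\Phi$ has a positive maximum. It is attained at an interior point with $d=|x-z|>0$. With $e=(x-z)/d$, the Hessian of $L\omega(|\cdot|)$ at $x-z$ is
\[
Z=-\frac{2L}r\,e\otimes e+\frac{L\omega'(d)}d\,(I-e\otimes e).
\]
The theorem on sums [CIL, Theorem 3.2] gives matrices $X,Y$ such that
\begin{equation}\label{sums}
X(\xi,\xi)-Y(\zeta,\zeta)\leq Z(\xi-\zeta,\xi-\zeta)+|\xi|^2+|\zeta|^2
\end{equation}
for all $\xi,\zeta$. Here $X$ is the Hessian of a limiting superjet of $v$ at $x$, and $Y-32mr^{-2}I$ is the Hessian of a limiting subjet at $z$. The gradients of both jets have length at most $3L$.

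Let $S=g^{-1/2}$, $\tilde X=S(x)XS(x)$ and $\tilde Y=S(z)YS(z)$. The viscosity inequalities and the bound $u\leq\Lambda$ imply
\begin{equation}\label{inout}
\tilde X+KI\in\Gamma_k,\qquad\tilde Y-KI\notin\Gamma_k,\qquad K=C\big(1+L^2+m/r^2\big).
\end{equation}

Step 2. Choose a unit vector $\tilde e$ with $S(x)\tilde e=\mu e$ and $\mu>0$; then $\mu\approx1$. Let $R=I-2\tilde e\otimes\tilde e$ and $a=\mu^2L/r$. We enlarge the constant in $K$ when needed. Taking $\xi=\mu e$ and $\zeta=0$ in (\ref{sums}), we get
\[
\tilde X(\tilde e,\tilde e)\leq-2a+K .
\]
Next take $\xi=S(x)\eta$ and $\zeta=S(z)R\eta$. Then $\xi-\zeta=2\mu(\tilde e\cdot\eta)e+O(d|\eta|)$, so that
\[
Z(\xi-\zeta,\xi-\zeta)\leq-4a(\tilde e\cdot\eta)^2+CLr|\eta|^2 .
\]
Thus $\tilde X+4a\,\tilde e\otimes\tilde e\leq R\tilde YR+KI$.

Now $K/a\leq C(1/C_0+C_0m)$. We fix $C_0$ large, and then require $m$ to be so small that $K\leq a/(3n)$. By Lemma \ref{Lcone}, applied to $\tilde X+KI$,
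\[
\tilde X+a\,\tilde e\otimes\tilde e+(K-a/n)I\in\Gamma_k .
\]
This matrix is at most $R(\tilde Y-KI)R$, which contradicts (\ref{inout}). Theorem \ref{T2} is proved.

\section{Proof of Theorem 1.1}

There are two small parameters. We first choose a radius $\rho$, and then choose $\varepsilon$ small depending on $\rho$.

Step 1. We solve the rotated equation. The Cauchy problem
\begin{equation}\label{CK}
w_{pp}=\frac{N[w]}{E[w]},\qquad w(y,0)=-a_1|y|^4+a_2|y|^2,\qquad w_p(y,0)=0
\end{equation}
is in Cauchy--Kovalevskaya form, and $E=1$ at the zero jet. Treating $a_1,a_2$ as extra variables, we obtain a solution that is analytic in $(y,p,a_1,a_2)$ near the origin.

For $a_1=a_2=0$, uniqueness shows that the solution is an even function $w_0(p)$, with $T[w_0]=\frac12p^2I$. Fix a cylinder $\mathcal C=\{|y|\leq r_0,\ |p|\leq p_0\}$ on which $w_0''\approx p^{2k-2}$, and near which the solutions with small $a_1,a_2$ exist and have $E\geq1/2$. The Legendre transform $U_0(t)$ of $w_0$ is even. For small $t>0$ it satisfies
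\begin{equation}\label{U0}
U_0\approx t^{1+\alpha},\qquad U_0'\approx t^\alpha,\qquad U_0''\approx t^{\alpha-1},\qquad\alpha=\frac1{2k-1}.
\end{equation}
Let $5\rho<\min\{r_0,w_0'(p_0)\}$, and set
\begin{gather*}
r=\rho/4,\qquad h(y)=|y|^4-2r^2|y|^2,\qquad\kappa=\varepsilon^{11/10},\\
\Pi=\{|y|\leq3r,\ |t|\leq2r\}\subset B_\rho .
\end{gather*}

Step 2. We construct the local model and its barriers.

\begin{proposition}\label{Pmodel}
For small $\varepsilon>0$ there are continuous functions $U,U^+,U^-$ on $\overline B_{4\rho}$ with the following properties.
\begin{enumerate}
\item[(i)] $U$ is smooth, $W[U]\in\Gamma_k$, and $U\to U_0$ in $C^1$ as $\varepsilon\to0$. Outside $\Pi$ we have $Q(e^{2U}g_0)=1$ and $U^\pm=U\pm\kappa$.
\item[(ii)] $U^+$ is smooth and $Q(e^{2U^+}g_0)<1$.
\item[(iii)] At each point, $U^-$ is touched from below by a smooth function $\varphi$. The $2$-jets of these functions lie in a compact set on which $W[\varphi]\in\Gamma_k$ and $Q(e^{2\varphi}g_0)>1$.
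\item[(iv)] If $t_\varepsilon\to0$, then $U^\pm=U_0(t)+\varepsilon h(y)+o(\varepsilon)$ uniformly for $|t|\leq t_\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\rho$, but not on $\varepsilon$. Put $s=(p^2+\varepsilon)^{1/2}$.

Step 2.1. Let $w$ solve (\ref{CK}) with $w(y,0)=-\varepsilon h(y)$. The function $w-w_0+\varepsilon h$ vanishes at $\varepsilon=0$, and vanishes to second order at $p=0$. Therefore
\begin{equation}\label{expand}
w=w_0(p)-\varepsilon h(y)+\varepsilon p^2G(y,p,\varepsilon)
\end{equation}
on $\mathcal C$, with $G$ analytic. We identify $e^\perp$ with $\mathbb R^{n-1}$ by a rotation that depends smoothly on $e$ and is the identity when $e=(0,1)$. From (\ref{expand}),
\begin{equation}\label{T}
|B[w]|\leq Cs^2,\qquad T[w]=\tfrac12p^2I+\varepsilon D^2h+O(\varepsilon s).
\end{equation}
In particular $|w_{pp}|\leq Cs^{2k-2}$. Note that $D^2h\geq12r^2I$ for $|y|\geq2r$. So there is a constant $K$ such that
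\begin{equation}\label{good}
T[w]\geq cs^2I,\quad w_{pp}\approx s^{2k-2}\qquad\text{outside }\ Z=\{|y|\leq2r,\ |p|\leq K\sqrt\varepsilon\}.
\end{equation}

Step 2.2. We perturb $w$ in three ways. Let $0\leq\eta(y)\leq1$ equal $1$ for $|y|\leq2r$ and be supported in $|y|<3r$. Taking $\eta$ to be the fourth power of a cut-off function, we have $|D\eta|+|D^2\eta|\leq C\sqrt\eta$. Define $p_1>0$ by $w_0'(2p_1)=r$. Let $\chi(p)$ be a cut-off function equal to $1$ for $|p|\leq p_1$ and supported in $|p|<2p_1$.

Choose also a smooth $\gamma(y)$, vanishing for $|y|\geq2r$, such that $D^2(h+\gamma)>0$ everywhere. For this it is enough to make $h+\gamma$ a convex function of $|y|^2$ with positive derivative. Set
\[
\zeta=\varepsilon^{7/5}s\,\eta\chi,\qquad w^\pm=w\pm(\zeta-\kappa),\qquad w^\circ=w+\zeta-\varepsilon\gamma\chi .
\]
We have $\zeta_{pp}=\varepsilon^{12/5}s^{-3}\eta$ for $|p|\leq p_1$, and $\zeta_{pp}=O(\varepsilon^{7/5})$ for $|p|\geq p_1$. In addition,
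\[
|\zeta|+|D_y\zeta|+|D_y^2\zeta|+s|\zeta_p|+s|D_y\zeta_p|\leq C\varepsilon^{7/5}s\sqrt\eta .
\]
Thus passing from $w$ to $w^\pm$ changes $B$ and $T$ by $O(\varepsilon^{7/5}s\sqrt\eta)$, which is $o(s^2)$. It follows that $T[w^\pm]>0$ outside $Z$. Since $\varepsilon^{7/5}=o(\kappa)$, it also follows that
\begin{equation}\label{NE}
\big|N[w^\pm]-N[w]\big|\leq C\varepsilon^{7/5}s^{2k-3}\sqrt\eta,\qquad\pm\big(E[w^\pm]-E[w]\big)\approx\kappa .
\end{equation}

Step 2.3. We claim that
\begin{equation}\label{signs}
\mathcal L[w^+]>0\ \text{ on }\mathcal C,\qquad\mathcal L[w^-]<0\ \text{ on }\mathcal C\setminus Z .
\end{equation}
Because $\mathcal L[w]=0$,
\[
\pm\mathcal L[w^\pm]=\zeta_{pp}E[w^\pm]\pm w_{pp}\big(E[w^\pm]-E[w]\big)\mp\big(N[w^\pm]-N[w]\big).
\]
For $|p|\geq p_1$, this is at least $c\kappa-C\varepsilon^{7/5}>0$. For $|p|\leq p_1$ and outside $Z$, (\ref{good}) and (\ref{NE}) give
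\[
\pm s^{4-2k}\mathcal L[w^\pm]\geq c\,\varepsilon^{12/5}s^{-3}\eta+c\,\varepsilon^{11/10}s^2-C\varepsilon^{7/5}s\sqrt\eta .
\]
If $s\geq\varepsilon^{1/4}$, the second term is at least $c\varepsilon^{27/20}s$. If $s\leq\varepsilon^{1/4}$, the sum of the first two terms is at least
\[
c\,\varepsilon^{7/4}s^{-1/2}\sqrt\eta\geq c\,\varepsilon^{11/8}s\sqrt\eta .
\]
Both $27/20$ and $11/8$ are less than $7/5$, so the right side is positive in either case.

On $Z$ we have $\zeta_{pp}\geq c\varepsilon^{9/10}$, whereas $|w_{pp}|+|N[w^+]|\leq C\varepsilon$. This completes the proof of (\ref{signs}). Together with (\ref{good}), it also shows that
\begin{equation}\label{convex}
w^+_{pp}>0\ \text{ and }\ w^\circ_{pp}>0\ \text{ on }\mathcal C,\qquad w^-_{pp}<0\ \text{ on }Z .
\end{equation}

Step 2.4. We rotate back. For $(y,t)\in\overline B_{4\rho}$, define
\[
U=\max_{|p|\leq p_0}(tp-w^\circ),\qquad U^\pm=\max_{|p|\leq p_0}(tp-w^\pm).
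\]
All three potentials converge to the strictly convex function $w_0$ in $C^1$. Hence the maximizing $p$ are interior and converge uniformly to $U_0'(t)$. With (\ref{expand}), this gives (iv). By (\ref{convex}), $U$ and $U^+$ are smooth, and $U\to U_0$ in $C^1$. Property (ii) follows from (\ref{signs}) and Proposition \ref{Prot}.

Outside $\Pi$, either $|y|>3r$ or every maximizer has $|p|>2p_1$. There $w^\circ=w$ and $w^\pm=w\mp\kappa$. So $U^\pm=U\pm\kappa$ and $Q(e^{2U}g_0)=1$ outside $\Pi$.

To finish (i), we check admissibility. For $|p|\leq p_1$, (\ref{T}) holds for $w^\circ$ with $h+\gamma$ in place of $h$. Hence $T[w^\circ]\geq cs^2I$ on all of $\mathcal C$. Since $0<w^\circ_{pp}\leq C$, Proposition \ref{Prot} yields
\[
\sigma_k(W[U])\geq cs^{2k-2}-Cs^{2k}.
\]
This is positive for $s\leq s_0$, with $s_0$ independent of $\varepsilon$. Where $s\geq s_0$, we have $w^\circ\to w_0$ in $C^2$ and $w_0''\geq c$, so $\sigma_k(W[U])\to e^{2kU_0}$ uniformly. Therefore $W[U]\in\Gamma_k$.

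Finally, a maximizer $p_*$ for $U^-$ belongs to the compact set $\{w^-_{pp}\geq0\}$, which misses $Z$. On this set $T[w^-]>0$ and $\mathcal L[w^-]<0$. Add $\theta(p-p_*)^2$ to $w^-$, with one small $\theta>0$ for all such points. At $p_*$ this preserves both inequalities and makes the second $p$-derivative at least $2\theta$. The function given by Proposition \ref{Prot} then touches $U^-$ from below and satisfies (iii).
\end{proof}

Step 3. We implant $U$ in $M$. In this step the constants are independent of $\rho$ and $\varepsilon$. After multiplying $g$ by a constant, we may assume $Q(g)>1$.

Take normal coordinates at a point of $M$. Cutting off $g-g_0=O(|x|^2)$ at scale $\rho$, we obtain a metric $g_1$ that equals $g_0$ on $B_{4\rho}$ and $g$ outside $B_{5\rho}$. It satisfies $\|g_1\|_{C^2}\leq C$ and $\|g_1-g\|_{C^1}\leq C\rho$. Put $m=\rho^{\alpha/2}$. By (\ref{U0}) and (i), for small $\varepsilon$,
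\begin{equation}\label{small}
|U|\leq Cm^2\rho,\qquad|DU|\leq Cm^2\qquad\text{on }B_{4\rho}.
\end{equation}

Fix a smooth convex function $\psi$ with $\psi=0$ on $(-\infty,1]$ and $\psi'>0$ on $(1,\infty)$. Set
\[
\Psi=m\rho\,\psi(|x|^2/\rho^2),\qquad q=\frac{2m}\rho\,\psi'(|x|^2/\rho^2).
\]
On $B_{4\rho}$ we have $D^2\Psi\geq qI$, $|D\Psi|\leq4\rho q\leq Cm$, and $0\leq\Psi\leq8\rho^2q$. Hence, for small $\rho$,
\[
W[U+\Psi]\geq W[U]+\tfrac12qI .
\]
In particular $W[U+\Psi]\in\Gamma_k$. Outside $\Pi$, superadditivity gives
\begin{equation}\label{inner}
\sigma_k^{1/k}\big(W[U+\Psi]\big)\geq e^{2U}+\tfrac12q\geq e^{2(U+\Psi)} .
\end{equation}

Next let $\vartheta$ be a fixed cut-off function in the chart, equal to $1$ near the origin. Define on $M$
\[
V=m\Big[C_1\vartheta\sqrt{\rho^2+|x|^2}-C_2\rho\Big].
\]
We choose $C_1>0$ and $C_2$ so that $C_1\sqrt5-C_2=\psi(4)-2$ and $C_1\sqrt{10}-C_2=\psi(9)+2$. Then $|V|+|\nabla V|\leq Cm$ and $\nabla^2V\geq-Cmg$ on $M$, while $D^2V\geq c(m/\rho)I$ on $B_{5\rho}$. By (\ref{small}),
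\[
V<U+\Psi-m\rho\ \text{ on }\partial B_{2\rho},\qquad V>U+\Psi+m\rho\ \text{ on }\partial B_{3\rho}.
\]

Let $\phi$ be a smooth convex function with $\phi(z)=\max\{z,0\}$ for $|z|\geq m\rho$. The following function is smooth on $M$:
\[
v=\begin{cases}
U+\Psi&\text{in }B_{2\rho},\\
V+\phi(U+\Psi-V)&\text{in }B_{3\rho}\setminus B_{2\rho},\\
V&\text{outside }B_{3\rho}.
\end{cases}
\]
In the middle region, $D^2v\geq\phi'D^2(U+\Psi)+(1-\phi')D^2V$ with $0\leq\phi'\leq1$. Thus
\[
W[v]\geq\phi'\,W[U]+(cm/\rho-C)I .
\]
In $B_{5\rho}\setminus B_{3\rho}$ we have $W_{g_1}[v]\geq(cm/\rho-C)g_1$. Outside $B_{5\rho}$ we have $W_g[v]\geq-A_g-Cmg$.

As $\rho\to0$, we have $m\to0$ and $m/\rho\to\infty$. Combining these bounds with (\ref{inner}), we see that $\hat g=e^{2v}g_1$ is admissible for small $\rho$, and
\[
\|\hat g-g\|_{C^1}\leq Cm,\qquad\hat g=e^{2U}g_0\ \text{ on }B_\rho,\qquad Q(\hat g)\geq1\ \text{ on }M\setminus\Pi .
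\]
We now fix $\rho$, as small as we please.

Step 4. We corrugate, and trap the solution. Let $\tau=1$ on $B_\rho$ and $\tau=1/Q(\hat g)$ elsewhere. This function is continuous, because $Q(\hat g)=1$ on $B_\rho\setminus\Pi$. Proposition \ref{Pcor}, with $\delta=\kappa$, gives a smooth admissible metric $g'$ with
\[
\|g'-g\|_{C^1}\leq Cm,\qquad g'=e^{2U}g_0\ \text{ on }B_\rho,\qquad|\ln Q(g')|<\kappa\ \text{ on }M\setminus\Pi .
\]
Define $\varphi^\pm=U^\pm-U$ on $B_\rho$, and $\varphi^\pm=\pm\kappa$ outside $\Pi$. The two definitions agree by (i). Note that $Q(e^{\pm2\kappa}g')=e^{\mp2k\kappa}Q(g')$. By (ii) and (iii), the following hold for $g''=g'$:
\begin{itemize}
\item $\varphi^+$ is smooth and $Q(e^{2\varphi^+}g'')<1$ on $M$;
\item at each point, $\varphi^-$ is touched from below by a smooth $\varphi$ such that, at this point, $e^{2\varphi}g''$ is admissible and has $Q>1$.
\end{itemize}
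By compactness they hold for all $g''$ in a $C^2$ neighborhood of $g'$, depending on $\varepsilon$.

Let $\tilde u$ be a viscosity solution on $(M,g'')$. Adding a positive constant to a conformal exponent lowers a positive $Q$, and subtracting one raises it. So a positive maximum of $\tilde u-\varphi^+$, or of $\varphi^--\tilde u$, would violate the definition of a viscosity solution. Hence $\varphi^-\leq\tilde u\leq\varphi^+$.

On $B_\rho$, the function $u=\tilde u+U$ solves (\ref{E}) for the metric $g_2=e^{-2U}g''$, and
\begin{equation}\label{trap}
U^-\leq u\leq U^+ .
\end{equation}
Put $a=\varepsilon r^2/4$. We shrink the neighborhood so that $\|g_2-g_0\|_{C^2}\leq c_0a$.

Step 5. Suppose that $u$ is $C^1$. Define $t_1>0$ by $U_0(t_1)=\varepsilon r^4/4$, so that $t_1^{1+\alpha}\approx\varepsilon$. By (\ref{trap}) and (iv),
\begin{equation}\label{asym}
u=U_0(t)+\varepsilon h(y)+o(\varepsilon)\qquad\text{for }|y|\leq2r,\ |t|\leq2t_1,
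\end{equation}
uniformly in $g''$ and $u$. We check the hypotheses of Proposition \ref{Pmax}. Theorem \ref{T2}, with $\ell=0$ on balls of radius $t_1$, gives
\[
|Du|\leq C(\varepsilon/t_1+t_1)\leq Ct_1^\alpha\leq c_0\qquad\text{for }|y|\leq r,\ |t|\leq t_1 .
\]
Now let $\ell(t)$ be the tangent line of $U_0$ at $t_1$, and let $0<\theta<1/2$. On the ball of radius $\theta t_1$ about $(y,t_1)$, (\ref{U0}) and (\ref{asym}) give $\osc(u-\ell)\leq(C\theta^2+o(1))t_1^{1+\alpha}$. By Theorem \ref{T2} again,
\[
|u_t(y,t_1)-U_0'(t_1)|\leq C\big(\theta+o(1)/\theta\big)t_1^\alpha .
\]
Fix $\theta$ small, and then take $\varepsilon$ small. As $U_0'(t_1)\geq ct_1^\alpha$, we get $u_t(y,t_1)>0$ for $|y|\leq r$. In the same way $u_t(y,-t_1)<0$.

Thus Proposition \ref{Pmax} applies. Since $h(0)=0$ and $h=-r^4$ on $|y|=r$, (\ref{max}) and (\ref{asym}) yield
\[
0\leq\frac{\varepsilon r^4}4-\varepsilon r^4+\frac{\varepsilon r^4}4+o(\varepsilon)=-\frac{\varepsilon r^4}2+o(\varepsilon).
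\]
This is false for small $\varepsilon$. So $u$ is not $C^1$, and Theorem \ref{T1} is proved.

\section{Proof of Theorem 1.3}

We work in a small coordinate ball, and again write $S=g^{-1/2}$.

Step 1. The Hessian is a measure. By Theorem \ref{T2}, $u$ is locally Lipschitz. So there is a constant $K$ such that $SD^2\varphi\,S+KI\in\Gamma_2$ whenever $\varphi$ touches $u$ from above. Recall that $|X|\leq\tr X$ on $\Gamma_2$. For every constant symmetric matrix $H$ with $|H|\leq1/2$, it follows that
\[
\tr\big(S(I+H)S\,D^2u\big)\geq-C
\]
in the viscosity sense. For linear uniformly elliptic operators with smooth coefficients, continuous viscosity subsolutions are distributional subsolutions [I]. Hence each left side is a Radon measure. Varying $H$, we find that all entries of $SD^2u\,S$, and thus of $D^2u$, are Radon measures.

Step 2. We prove twice differentiability almost everywhere. Since $Du\in BV_{\mathrm{loc}}$, for almost every $x_0$ there is a quadratic polynomial $P$ such that $v=u-P$ satisfies
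\begin{equation}\label{L1}
\int_{B_r(x_0)}|v|\,dx=o(r^{n+2});
\end{equation}
see [EG, Sections 6.1 and 6.4]. Let $r$ be small and $B_s(z)\subset B_r(x_0)$. Theorem \ref{T2}, with $\ell$ the tangent plane of $P$ at $z$, gives
\[
\Lip\big(v;B_{s/2}(z)\big)\leq C\Big(\frac1s\sup_{B_s(z)}|v|+s\Big).
\]
Averaging over $B_{\theta s}(z)$, where $0<\theta<1/2$, we obtain
\[
|v(z)|\leq\frac C{(\theta s)^n}\int_{B_r(x_0)}|v|\,dx+C\theta\Big(\sup_{B_s(z)}|v|+s^2\Big).
\]
Let $d(z)=r-|z-x_0|$ and $Y=\sup_{B_r(x_0)}d^n|v|$. The choice $s=d(z)/2$ leads to
\[
Y\leq C\theta^{-n}\int_{B_r(x_0)}|v|\,dx+C\theta Y+C\theta r^{n+2}.
\]
For every small $\theta$, (\ref{L1}) then gives $\limsup_{r\to0}r^{-n-2}Y\leq C\theta$. Hence $u-P=o(|x-x_0|^2)$.

Step 3. We show that $u$ is smooth near each such $x_0$. For a symmetric matrix $X$ and $z\in\mathbb R$, let $F(X,z)$ be the unique number $s$ with
\[
X-sI\in\Gamma_k,\qquad\sigma_k(X-sI)=e^{2kz}.
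\]
The function $F$ is smooth, and its derivative in $X$ is positive definite. Our definition says exactly that $F(SW_g[u]S,u)=0$ in the usual viscosity sense. Testing with $P\pm\theta|x-x_0|^2$ shows that $P$ satisfies this equation at $x_0$.

The functions $v_r(x)=r^{-2}v(x_0+rx)$ tend to zero uniformly on $B_1$. They solve elliptic equations $G_r(D^2v_r,Dv_r,v_r,x)=0$, where $G_r$ is smooth in all its arguments and in $r$, up to $r=0$. The operator $G_0$ depends only on the Hessian, and $G_0(0)=0$. By the implicit function theorem, $G_r=0$ has a solution $\phi_r$ with zero boundary values such that $\phi_r\to0$ in $C^{4,1/2}(\overline B_1)$.

We now use Savin's small perturbation theorem [S, Theorem 1.1]. It applies to elliptic operators $G(X,\xi,z,x)$ that satisfy $G(0,0,0,x)=0$ and are $C^2$ and uniformly elliptic for $(X,\xi,z)$ near zero. It states that a viscosity solution in $B_1$ is $C^{2,\beta}$ in $B_{1/2}$, provided its supremum norm is small in terms of these data.

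The equation for $v_r-\phi_r$ satisfies these hypotheses with constants independent of small $r$. Therefore $u$ is $C^{2,\beta}$ near $x_0$, and then smooth by Schauder theory. The set of points near which $u$ is smooth is open and has full measure. This proves Theorem \ref{T3}.

\end{document}
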